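\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\swapnumbers
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\OC}{\mathcal O}\newcommand{\FC}{\mathcal F}\newcommand{\GC}{\mathcal G}
\newcommand{\LC}{\mathcal L}\newcommand{\EC}{\mathcal E}\newcommand{\MC}{\mathcal M}
\newcommand{\UC}{\mathcal U}\newcommand{\one}{\mathbf 1}
\newcommand{\ez}[1]{\langle #1\rangle}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Eis}{Eis}\DeclareMathOperator{\Hck}{Hck}
\DeclareMathOperator{\St}{St}\DeclareMathOperator{\Speh}{Speh}
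\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Torsion primes of Rapoport--Zink towers]{The torsion primes of the Rapoport--Zink tower of a simple $p$-divisible group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Boyer proved that the $\Z_l$-cohomology of the Lubin--Tate tower is torsion free. We determine, for every simple $p$-divisible $\OC_K$-module, the primes $l\neq p$ at which the cohomology of its Rapoport--Zink tower is torsion free. Let $d$ be the height, $r$ the dimension, with $2\le r<d/2$, and $e$ the order of $q$ modulo $l$. There is no torsion if and only if either $e>d$, or $e>d-d/r$ and $e$ is prime to $d$. Freeness is deduced from the Lubin--Tate case by Hecke operators and Eisenstein series on the Fargues--Fontaine curve. Torsion is forced by Chern classes.
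\end{abstract}
\maketitle

\section*{Introduction}

Let $K$ be a finite extension of $\Q_p$ with residue field $\F_q$, and let $l\ne p$. In \cite{B1} Boyer computed the $\overline\Q_l$-cohomology of the Lubin--Tate tower of $K$, and in \cite{B2} he proved that its integral cohomology has no torsion. This tower is the case $r=1$ of the Rapoport--Zink tower $\MC_{r,d}$ of a simple $p$-divisible $\OC_K$-module of height $d$ and dimension $r$. The aim of this paper is to find the exact range of validity of his theorem in this family. By duality we may assume $r\le d/2$.

\begin{main}
Let $1\le r\le d/2$ be prime to $d$, and let $e$ be the order of $q$ in $\F_l^\times$. The $\Z_l$-cohomology of $\MC_{r,d}$ is torsion free, in all degrees and at all levels, if and only if one of the following holds:
\[
\mathrm{(a)}\ r=1;\qquad \mathrm{(b)}\ e>d;\qquad \mathrm{(c)}\ e>d-\frac dr\ \text{ and }\ \gcd(e,d)=1.
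\]
\end{main}

For instance, torsion occurs exactly for $e\in\{1,2,5\}$ in slope $2/5$, for $e\in\{1,2,3,4,7\}$ in slope $3/7$, and for $e\in\{1,2,3,4,6,9\}$ in slope $2/9$. Case (a) is Boyer's theorem, which we use and do not reprove. We do not compute the torsion subgroups when they are nonzero, and we do not treat non-simple groups.

We work on the stack $\Bun_d$ of Fargues and Scholze \cite{FS}. The cohomology of $\MC_{r,d}$ is a stalk of a Hecke operator applied to sheaves supported at the bundle $\OC(r/d)$.

\medskip
\noindent\textbf{Fact 1.} \emph{When the parameter is multiplicity free, the standard Hecke operator is a sum of autoequivalences. In characteristic zero and at banal primes, these carry the irreducible sheaves supported at $\OC(1/d)$ to those supported at $\OC(r/d)$.}
\medskip

Two exact sequences between the representations which occur in the Lubin--Tate tower then determine everything, and this gives (b). Case (c) is harder, because the parameter $1,q,\dots,q^{d-1}$ has repetitions modulo $l$. We argue by induction on their number. Jacquet functors show that a constituent of the torsion has very few exponents, and the Serre relations reduce these to two families, which can be computed.

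\medskip
\noindent\textbf{Fact 2.} \emph{Chern classes of the universal bundle commute with Hecke operators, so they act by zero on the cohomology complex of the tower. They do not act by zero on its top cohomology group, seen in the derived category of representations.}
\medskip

If there is no torsion, the top group must therefore have extensions with the groups just below it. The rational cohomology leaves no room for these outside (a), (b) and (c).

Section 1 sets up the formalism. Section 2 treats (b) and the rational cohomology, Section 3 treats (c), and Section 4 produces torsion. The facts we need on representations are in Appendix A.

Let us finally mention related work. The splitting of Hecke operators into autoequivalences appears in \cite{AL} for irreducible parameters. Integral results are known at sufficiently generic parameters, see \cite{Ko,YZ,Zo}; the parameters which matter here contain $\tau\oplus\tau(1)$ and are not generic. That generalized Steinberg representations behave like shifted line bundles is an idea from \cite{He} and \cite{Han}. The rational formula of Corollary~\ref{rat} is the one suggested by the categorical conjecture, on which see \cite{HM}, and we claim no novelty for it. The Lefschetz operator of \S\ref{s-gcd} was brought into this subject by Dat \cite{D2}. Playing torsion-freeness against periodic resolutions is familiar for Deligne--Lusztig varieties, cf.\ \cite{DR}.

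\tableofcontents

\section{Geometric background}

We write $\varpi$ for a uniformizer of $K$, $\nu=|\det|$, and $U$ for the first congruence subgroup of $GL_n(\OC_K)$. Let $E\ni\sqrt q$ be a finite extension of $\Q_l$, enlarged when necessary, with ring of integers $R$ and residue field $\F$. The coefficient ring $\Lambda$ is $R$ or $E$. A complex of $R$-modules is called \emph{torsion free} if its cohomology groups are.

\subsection{Rapoport--Zink spaces}

Let $0<r<d$ be coprime. Up to isogeny there is one isoclinic $\varpi$-divisible $\OC_K$-module over $\overline\F_q$ of height $d$ and dimension $r$. Its group of quasi-isogenies is $D^\times$, for a central division algebra $D$ of degree $d$. Let $\MC_{r,d}=(\MC_{r,d,n})_{n\ge1}$ be the geometric generic fibre of its Rapoport--Zink tower \cite{RZ}, and $\MC^{(0)}_{r,d}$ the part where the quasi-isogeny has height $0$. The dimension is $N=r(d-r)$. Put
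\[
\UC_{r,d}=\bigoplus_i\varinjlim_n H^i_c(\MC_{r,d,n},\Z_l).
\]

\begin{theo}\label{main}
Let $r'=\min(r,d-r)$. Then $\UC_{r,d}$ is torsion free if and only if $r'=1$, or $e>d$, or $e>d-d/r'$ and $\gcd(e,d)=1$.
\end{theo}

\begin{rema}
Each finite level is a direct summand of $\UC_{r,d}$. The complex $R\Gamma_c(\MC^{(0)}_{r,d,n},\Z_l)$ is perfect by \cite[IX.3.1]{FS}. By Poincar\'e duality the theorem therefore also holds for cohomology without supports, which is the form used in \cite{B2}.
\end{rema}

The towers $\MC_{r,d}$ and $\MC_{d-r,d}$ are isomorphic, and $r=1$ is \cite{B2}. \emph{From now on $2\le r<d/2$}, so that $d\ge5$.

\subsection{Hecke operators and Eisenstein series}

We use the categories $D(\Bun_n,\Lambda)$ of \cite{FS}, with the six functors as in \cite{HHS}. Our objects live on a single component, so they have a degree and a slope. If $\pi$ is a representation of the automorphism group of a semistable bundle, $\ez\pi$ denotes its extension by zero. The stalk of $X$ at the trivial bundle is $\Gamma X$. Let $V$ be the standard representation or its dual, chosen so that the Hecke operator $T_V$ lowers the degree by one.

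By \cite[Lecture 24]{SW} and \cite[\S IX.3]{FS}, for a representation $\rho$ of $D^\times=\operatorname{Aut}\OC(r/d)$ we have
\begin{equation}\label{RZ}
\Gamma T_{\wedge^rV}\ez\rho\simeq R\Gamma_c(\MC_{r,d})\otimes^{\mathbb L}_{D^\times}\rho\,[N]\simeq R\Gamma_c(\MC^{(0)}_{r,d})\otimes^{\mathbb L}_{\OC_D^\times}\rho\,[N],
\end{equation}
the second isomorphism being one of complexes of $\Lambda$-modules. This gives the following.

\begin{lemm}\label{crit}
If $\UC_{r,d}$ is torsion free, so is $\Gamma T_{\wedge^rV}\ez\rho$ for every $R$-representation $\rho$ which is projective over $\OC_D^\times$. Conversely, let $l\nmid q^d-1$. If every irreducible representation of $D^\times/\varpi^\Z$ has a lattice $\rho$ with $\Gamma T_{\wedge^rV}\ez\rho$ torsion free, then $\UC_{r,d}$ is torsion free.
\end{lemm}

Let $P$ be a maximal parabolic subgroup with Levi quotient $M$. We write $X*Y=\Eis_{P!}(X\boxtimes Y)$ and $\CT=\CT_{P!}$ for the normalized functors of \cite{HI,HHS}. The first factor corresponds to the subbundle. The part of $\CT$ where the subbundle has rank $a$ and degree $\delta$ is $\CT_{a,\delta}$. The stalk of $\CT X$ at the trivial $M$-bundle is the Jacquet module of $\Gamma X$.

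\begin{lemm}\label{supp}
\emph{(i)} If $X$ has larger slope than $Y$, then $X*Y$ vanishes on the semistable locus. If both have degree $0$, then $\Gamma(X*Y)=\Gamma X\times\Gamma Y$. For representations of general linear groups, $\ez\pi*\ez{\pi'}=\ez{\pi\times\pi'}$.

\emph{(ii)} $X$ is supported on the semistable locus if and only if $\CT_{a,\delta}X=0$ whenever $\delta/a$ exceeds the slope of $X$. If $X$ has quasi-compact support, then $\CT_{a,\delta}X=0$ for $\delta\gg0$.
\end{lemm}

\begin{proof}
A subbundle of degree $0$ of a trivial bundle is trivial with trivial quotient, and an extension of trivial bundles is trivial. Everything then follows from the definitions, except the ``if'' in (ii). Let $\EC_1$ be the first Harder--Narasimhan step of an unstable bundle $\EC$. As $\Ext^1(\EC/\EC_1,\EC_1)=0$, the stalk of $\CT X$ at $(\EC_1,\EC/\EC_1)$ is a shifted twist of the stalk of $X$ at $\EC$.
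\end{proof}

Let $\partial^\delta X$ be $\CT_{1,\delta}X$, seen as an object on $\Bun_{n-1}$ with an action of $K^\times$.

\begin{lemm}\label{mackey}
If no bundle in the support of $Y$ has a line subbundle of degree $>\delta$, there is an equivariant triangle
$X*\partial^\delta Y\to\partial^\delta(X*Y)\to\partial^\delta X*Y$.
\end{lemm}

\begin{proof}
The middle term is computed on the stack of bundles $\EC$ with a subbundle $\EC_1$ and a line subbundle $\LC$ of degree $\delta$. Put $\EC_2=\EC/\EC_1$. Where $\LC\to\EC_2$ is nonzero it is a subbundle, by hypothesis, and $\EC=(\EC/\LC)\times_{\EC_2/\LC}\EC_2$. This open part gives the first term. The closed part classifies flags $\LC\subset\EC_1\subset\EC$. Given $\LC\subset\EC_1$ and $\EC_1/\LC\subset\EC/\LC$, these form a torsor under the Picard stack of extensions of $\EC_2$ by $\LC$. Its compactly supported cohomology is inverse to its dualizing complex \cite[\S2]{HI}, and cancels the two normalizing factors attached to the pair $(\LC,\EC_2)$. This gives the third term. On the open part, the factors attached to $(\LC,\EC_1)$ and $(\EC_1,\LC)$ cancel each other.
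\end{proof}

The next statement is \cite[Theorem 6.1]{Ham} for Eisenstein series from a Borel subgroup. The argument, which is also that of \cite[IX.7.2]{FS}, does not depend on the parabolic.

\begin{prop}\label{filt}
Let $W$ be a representation of $GL_n^I$, and $W=\bigoplus W_k$ its weight decomposition under the centre of the first factor of $M$, embedded diagonally. Then $\CT\circ T_W$ and $T_W\circ\Eis$ have finite filtrations with graded pieces $T_{W_k}\circ\CT$ and $\Eis\circ T_{W_k}$. They are equivariant for the Weil groups, functorial in $W$, and compatible with fusion.
\end{prop}

\begin{proof}
By base change, both functors are computed on the stack of modifications $\EC\dashrightarrow\EC'$ together with a subbundle of one of the two bundles. Stratify it by the degree of the induced subbundle of the other one. The strata are the open and closed parts of $\Hck_P$ on which the two degrees are fixed, and excision gives the filtrations. Each of the two maps $\Hck_P\to\Hck_M\times_{\Bun_M}\Bun_P$ is locally a base change of $\mathrm{Gr}_P\to\mathrm{Gr}_M$. Integrating the Satake sheaf of $W$ along it gives the Satake sheaf of the restriction of $W$ to $M^I$, compatibly with fusion \cite[VI.7.13, VI.9.6]{FS}. The shift and the cyclotomic twist in that statement, cf.\ \cite[\S IX.7]{FS}, are absorbed by the normalization of $\Eis$ and $\CT$.
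\end{proof}

\subsection{Contents}\label{s-cont}

Fix a supercuspidal $E$-representation $\varrho$ of $GL_g(K)$. Put $\varrho_j=\varrho\nu^{-j}$, and let $\tau_j$ be the corresponding representation of $W_K$ on $V$. If $\Lambda=E$, a \emph{letter} is an integer. If $\Lambda=R$, we assume that $\varrho$ is integral with supercuspidal reduction, and a letter is an element of $\Z/\epsilon$, where $\epsilon$ is the period of the reductions $\bar\varrho_j$. A \emph{content} $\gamma$ is a finite multiset of letters. A letter of multiplicity one or two is called \emph{simple} or \emph{double}.

The spectral action of \cite[Chapter X]{FS} exists for $GL_n$ at every $l\ne p$. Let $Z_n$ be the spectral Bernstein centre. We say that $X$ \emph{has content} $\gamma$ if it is killed by an ideal $J$ such that $Z_n/J$ is a finite local $\Lambda$-algebra with closed point $\bigoplus_{j\in\gamma}\tau_j$, reduced modulo $l$ if $\Lambda=R$. For irreducible $E$-representations of $GL_n(K)$ and of its inner forms, this is the usual semisimplified parameter, by \cite[IX.7.4]{FS} and \cite[Theorem 1.0.3]{HKW}.

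By Proposition~\ref{filt}, $\Eis$ and $\CT$ commute with excursion operators. So contents add under $*$. Since $Z_a\otimes Z_{n-a}$ is finite over $Z_n$ on each component \cite{DHKM}, $\CT X$ is a direct sum of objects $\CT_{\gamma',\delta}X$, where $\gamma'\subset\gamma$ is the content of the first factor.

For $g=1$ we write $\partial^\delta_j$ for the summand of $\partial^\delta$ given by the letter $j$. For $g>1$ and $\varrho$ of depth zero, $\partial_j^0X$ denotes the $U$-invariants of $\CT_{\{j\},0}X$ at the trivial bundle of rank $g$. We have $\Gamma\partial_j^0=\partial_j\Gamma$, where $\partial_j$ is the corresponding exact functor on representations. If $j$ is simple in $X$ and absent from $Y$, and $Y$ has quasi-compact support, then for $g=1$ and every $\delta$
\begin{equation}\label{mackey2}
\partial_j^\delta(X*Y)=\partial^\delta_jX*Y .
\end{equation}
For large $\delta$ this is Lemma~\ref{mackey}. The twists $T_j$ defined next reduce the general case to that one.

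Complete $Z_n$ at $\gamma$. Lifting the matrix units of $\prod_j\End(\tau_j)$, or of its reduction, decomposes the universal representation as
\[
V=\bigoplus_jV_j^{\oplus g},
\]
where the rank of $V_j$ is the multiplicity of $j$. Tensor constructions on the $V_j$ act on objects of content $\gamma$, as direct summands of Hecke operators. For a simple letter, $T_j:=T_{V_j}$ is an autoequivalence which lowers the degree by one. For a family of integers $\beta=(\beta_j)$ let $T_\beta$ be the action of
\[
\bigotimes_{j\text{ simple}}V_j^{\otimes\beta_j}\otimes\bigotimes_{j\text{ not simple}}\wedge^{\beta_j}V_j .
\]
We call $T_\beta$ a \emph{simple twist} if $\beta$ is supported on simple letters.

Suppose that all multiplicities are at most two, and that $l$ is odd if some letter is double. Then the idempotents defining $T_\beta$ are built from Weil group actions and from morphisms of representations. So Proposition~\ref{filt} gives the following rules.
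\begin{itemize}
\item $T_\beta(X*Y)$ is filtered by the $T_{\beta'}X*T_{\beta''}Y$ obtained by expanding $V_j=V_j'\oplus V_j''$. In particular a simple letter acts on the factor which contains it.
\item For a simple twist, $\CT_{\gamma',\delta}T_\beta X=T_\beta\CT_{\gamma',\delta+\beta(\gamma')}X$, where $\beta(\gamma')=\sum_{j\in\gamma'}\beta_j$.
\item For $g=1$ and a double letter $j$, $\partial_j^0T_\beta X$ is filtered by the $T_{\beta-\delta u_j}\partial_j^\delta X$ with $\delta$ and $\beta_j-\delta$ in $\{0,1\}$. Here $u_j$ is the $j$-th basis vector.
\end{itemize}

\begin{rema}
Suppose the content is multiplicity free over $E$. Then these filtrations split over $E$, because each $V_j$ becomes a sum of line bundles. So does the triangle of Lemma~\ref{mackey}, because $K^\times$ acts on its two ends through different characters. We shall often use that \emph{a complex with a finite filtration which splits over $E$, and whose graded pieces are torsion free, is torsion free}. Indeed the connecting maps vanish on cohomology.
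\end{rema}

\subsection{Chern classes}\label{s-chern}

We may compute Hecke operators after base change to an algebraically closed perfectoid field, with legs at a point $x$ of the curve. For a point $y$, the Chern class $c_i(\EC_y)$ of the fibre of the universal bundle gives a natural transformation $X\to X[2i]$. If $y\ne x$ it commutes with Hecke operators, since a modification at $x$ does not change $\EC_y$. On a finite subgroup of $GL_n(K)$ it restricts to the Chern class of the tautological representation.

Let $\sigma\in GL_n(\OC_K)$ have order $l$ and exactly $i$ eigenvalues different from $1$. Then $c_i$ restricts to a generator of $H^{2i}(\langle\sigma\rangle,R)$. Such a $\sigma$ exists in $SL_n(\OC_K)$ for $i=\max(e,2)\le n$.

\begin{lemm}\label{gap}
Let $Y$ be a bounded complex of smooth representations with top cohomology $L=H^n(Y)$. If $\Ext^{2i-1-v}(H^{n-v}(Y),L)=0$ for $1\le v<2i$, then $\Ext^{2i}(L,L)\to\Hom(Y,L[2i-n])$ is injective.
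\end{lemm}

\begin{proof}
The kernel is the image of $\Hom((\tau_{<n}Y)[1],L[2i-n])$, which vanishes by d\'evissage.
\end{proof}

\section{On the sheaves attached to a segment}

\subsection{Two triangles}

\begin{defi}\label{seg}
Let $\Delta=[a,b]\subset\Z$ be a segment of length $t$. It is \emph{banal} if $\Lambda=E$, or if $\Lambda=R$ and $l\nmid q^{gi}-1$ for $1\le i\le t$. It is \emph{overlapping} if $\Lambda=R$, $\varrho$ is an unramified character, $e\geq3$ and $e<t<2e$.
\end{defi}

In this section $\Delta$ is banal or overlapping. In both cases $l\nmid q^{gt}-1$ if $\Lambda=R$. In a banal segment all letters are simple. We use the words $w$, the functors $\Phi_w$ and the representations $\pi_I$, $\St_\Delta$, $\Speh_\Delta$ of \S\ref{a-words}.

Let $\FC_\Delta$ be the extension by zero, from the point $\OC(1/gt)$, of the Jacquet--Langlands transfer of $\St_\Delta$, or of a lattice in it if $\Lambda=R$. Every subsheaf of colength one of $\OC(1/gt)$ is trivial, so $T_V\FC_\Delta$ is supported at the trivial bundle. Its stalk is given by \eqref{RZ} for the Lubin--Tate tower. The results of Boyer which we use are the following.

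\begin{theo}[{\cite[Th\'eor\`eme 2.3.5]{B1}, \cite{B2}}]\label{LT}
Over $E$ we have $T_j\FC_\Delta=\ez{\pi_{[j,b-1]}}[j-b]$ for $j\in\Delta$. Over $R$ the complex $\Gamma T_V\FC_\Delta$ is torsion free.
\end{theo}

\begin{rema}
The indexing is forced by our conventions. By Lemma~\ref{supp}(ii) every word of $\Gamma T_j\FC_\Delta$ ends with $j$, and this characterizes $\pi_{[j,b-1]}$.
\end{rema}

For $\lambda\in\Z^\Delta$ such that $\lambda-u_b$ is supported on simple letters, put
\[
\LC(\lambda)=\LC_\Delta(\lambda)=T_{u_b-\lambda}\FC_\Delta,\qquad x_i(\lambda)=\sum_{j>i}\lambda_j\quad(a\le i<b).
\]
This object has degree $|\lambda|=\sum\lambda_j$. For a subsegment $A$, we define $\LC_A(\lambda)$ by restricting $\lambda$.

\begin{prop}\label{tri}
Let $i,i+1\in\Delta$ be simple. Put $A=[i+1,b]$, $B=[a,i]$ and $\lambda^+=\lambda+u_{i+1}-u_i$. There are triangles
\begin{gather}
\LC(\lambda^+)[1]\longrightarrow\LC_A(\lambda)*\LC_B(\lambda)\longrightarrow\LC(\lambda),\label{T1}\\
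\LC(\lambda)\longrightarrow\LC_B(\lambda)*\LC_A(\lambda)\longrightarrow\LC(\lambda^+)[1].\label{T2}
\end{gather}
\end{prop}

\begin{proof}
The segments $A$ and $B$ are banal. After a simple twist we may assume $\lambda=u_b-u_{i+1}$. By Theorem~\ref{LT} we must then find exact sequences
\[
0\to L_i\to\Speh_A\times\St_B\to L_{i+1}\to0,\qquad 0\to L_{i+1}\to\St_B\times\Speh_A\to L_i\to0,
\]
where $L_j$ is $\pi_{[j,b-1]}$ or a given lattice in it. Over $E$ they follow from Frobenius reciprocity. Over $R$ they follow because the lattices in $\pi_{[j,b-1]}$ are all homothetic, by Lemmas~\ref{A1} and~\ref{A2}.
\end{proof}

Passing from $\lambda$ to $\lambda^+$ raises $x_i$ by one and fixes $|\lambda|$ and the other $x_j$.

\begin{lemm}\label{inf}
Fix $\beta$, a word $w$, $|\lambda|$ and the $x_j$ for $j\ne i$. Then $\Phi_w\Gamma T_\beta\LC(\lambda)$ vanishes for $x_i\ll0$ if $i+1$ precedes $i$ in $w$, and for $x_i\gg0$ otherwise.
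\end{lemm}

\begin{proof}
Let $\gamma$ be the content of an initial part of $w$ containing just one of $i,i+1$. The functor $\Phi_w\Gamma$ factors through $\CT_{\gamma,0}$. Now $\CT_{\gamma,0}T_\beta\LC(\lambda)$ is a simple twist of $\CT_{\gamma,\delta}X$, for a fixed $X$ with quasi-compact support, and $\delta\to+\infty$ in the stated direction.
\end{proof}

\subsection{Banal segments}

Put $f(x)=\max(0,2x-1)$.

\begin{theo}\label{banal}
Let $\Delta$ be banal and $|\lambda|=0$. Then $\Gamma\LC(\lambda)$ is concentrated in degree $\sum_if(x_i)$, where it is $\pi_I$, or a lattice in it, with $I=\{i:x_i\ge1\}$. If all $x_i$ are $0$ or $1$, then $\LC(\lambda)$ is supported at the trivial bundle.
\end{theo}

\begin{proof}
We use induction on $t$, the case $t=1$ being Theorem~\ref{LT}. Fix $i$. By Lemma~\ref{supp}(i), $\Gamma$ kills the middle term of \eqref{T1} if $x_i\ge1$, and that of \eqref{T2} if $x_i\le-1$. Thus
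\[
\Gamma\LC(\lambda^+)=\Gamma\LC(\lambda)[-2]\quad(x_i\ge1),\qquad\Gamma\LC(\lambda^+)=\Gamma\LC(\lambda)\quad(x_i\le-1).
\]
Suppose $i+1$ precedes $i$ in $w$. By Lemma~\ref{inf}, $\Phi_w\Gamma\LC(\lambda)=0$ for all $x_i\le0$. For $x_i=0$, \eqref{T1} then gives
\[
\Phi_w\Gamma\LC(\lambda^+)=\Phi_w\bigl(\Gamma\LC_A(\lambda)\times\Gamma\LC_B(\lambda)\bigr)[-1].
\]
Suppose $i$ precedes $i+1$. Then $\Phi_w\Gamma\LC(\lambda)=0$ for all $x_i\ge1$. For $x_i=0$, \eqref{T2} gives $\Phi_w\Gamma\LC(\lambda)=\Phi_w(\Gamma\LC_B(\lambda)\times\Gamma\LC_A(\lambda))$.

By induction, $\Phi_w\Gamma\LC(\lambda)$ vanishes unless $w$ is a word of $\pi_I$. In that case it is $\boxtimes_k\varrho_{w_k}$, or a lattice in it, placed in degree $\sum f(x_i)$. The $\Phi_w$ are exact and detect nonzero representations (Lemma~\ref{A1}), so the first assertion follows.

The second assertion holds for $\lambda=0$. We raise coordinates from $0$ to $1$ using \eqref{T1}, whose middle term is supported at the trivial bundle by induction.
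\end{proof}

Now let $d=gt$ and $\Delta=[1,t]$. Define $\theta\in\Z^\Delta$ by $\theta_1+\dots+\theta_i=\lfloor ri/t\rfloor$. Let $\rho$ be the transfer of $\St_\Delta$ to $D^\times$.

\begin{prop}\label{ident}
If $\Delta$ is banal, there is an integer $s$ such that $\LC(\theta)[s]$ is the extension by zero of $\rho$, or of a lattice in it. If $\OC_D^\times$ acts on $\rho$ through an $l$-group, then $s=0$.
\end{prop}

\begin{proof}
Let $\gamma\subset\Delta$. Choose $\lambda$ of degree $0$ with $x_i=0$ for $i\in\gamma$ and $x_i=1$ for $i\notin\gamma$. As $\LC(\lambda)$ is supported at the trivial bundle, $\CT_{\gamma,\delta}\LC(\theta)\ne0$ forces $\delta\le(\theta-\lambda)(\gamma)$. The $i$-th partial sum of $\theta-\lambda$ is $\lfloor ri/t\rfloor+x_i$, with $x_0=x_t=0$. It is $\le ri/t$ if $i\in\gamma$ and $\ge ri/t$ otherwise. Summing over the maximal intervals of $\gamma$ gives $\delta\le r|\gamma|/t$. By Lemma~\ref{supp}, $\LC(\theta)=\ez M$ for a complex $M$ of representations of $D^\times$.

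Hecke operators preserve compact objects and universally locally acyclic objects \cite[IX.2.2]{FS}, so $M$ is perfect over $\Lambda$. Simple twists are equivalences, so after extension of scalars to $E$ or $\F$ the endomorphisms of $M$ are scalars. Over these fields the pro-order of $\OC_D^\times$ is invertible. Hence the representations of $D^\times$ have homological dimension one, and the indecomposables of finite length are iterated self-extensions of an irreducible. So $M$ becomes a shifted irreducible representation over each field. In particular it is a shifted lattice if $\Lambda=R$. Its parameter identifies it with $\rho$.

For the last assertion we work over $E$, and mark with a prime the objects attached to $\rho^\vee$. The object $\ez\rho[-s]$ is a summand of $T_{V^\vee}^{r-1}\FC_\Delta$. Bernstein--Zelevinsky duality commutes with $T_{V^\vee}$ \cite[IX.2.2]{FS}, and sends $\ez\rho$ to $\ez{\rho^\vee}[-1]$ and $\FC_\Delta$ to $\FC'[-1]$. So $\ez{\rho^\vee}[s]=\LC'(\theta)[s+s']$ is a summand of $T_{V^\vee}^{r-1}\FC'$, hence is one of the $\LC'(\lambda)$. Applying Theorem~\ref{banal} to all twists gives $\lambda=\theta$ and $s+s'=0$. Under our hypothesis the restrictions of $\rho$ and $\rho^\vee$ to $\OC_D^\times$ are Galois conjugate over $\Q_l$. So \eqref{RZ} is nonzero in the same degrees for both, and $s=s'$.
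\end{proof}

Since $\wedge^rV$ is a sum of tensor products of the line bundles $V_j$, we obtain the following.

\begin{coro}\label{rat}
Let $\Delta$ be banal. Over $R$, the complex $\Gamma T_{\wedge^rV}\ez{\rho}$ is torsion free for a suitable lattice $\rho$. Over $E$, its summands are indexed by the multisets $S$ of $r$ letters with multiplicities $\le g$. The summand given by $\bigotimes_{j\in S}V_j$ is $\pi_I$ in degree $\sum_if(x_i)-s$, where
\[
x_i=\#\{j\in S:j\le i\}-\lfloor ri/t\rfloor,\qquad I=\{i:x_i\ge1\}.
\]
\end{coro}

\subsection{Removing an end}

\begin{lemm}\label{ends}
Let $g=1$ and $t\ge2$.

\emph{(i)} $\partial^\delta\FC_\Delta=0$ for $\delta>0$. The object $\partial^0\FC_\Delta$ is an extension of shifts of $\FC_{[a+1,b]}$, with letter $a$, and of $\FC_{[a,b-1]}$, with letter $b$.

\emph{(ii)} Let $\Delta$ be banal, $j$ an end of $\Delta$ and $j'$ its neighbour. For $\delta\le0$, the object $\partial_j^\delta\FC_\Delta$ is a shift of $T_{j'}^\delta\FC_{\Delta\setminus j}$.
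\end{lemm}

\begin{proof}
(i) The vanishing is clear. The quotient of $\OC(1/t)$ by a subbundle $\OC$ is $\OC(1/(t-1))$, and every nonsplit extension is stable. So $\partial^0\FC_\Delta$ is given by the compactly supported cohomology of $\Ext^1(\OC(1/(t-1)),\OC)\setminus\{0\}$. By \cite[\S2]{HI} and excision this consists of two characters, whose restrictions to $K^\times$ differ by $\nu^{t-1}$. Over $E$ their letters lie in $\Delta$, so they are $a$ and $b$. The contents then determine both characters.

(ii) Let $j=a$ and take $i=a$ in \eqref{T2}. By \eqref{mackey2}, $\partial_a^0$ kills the middle term if $\lambda_a\ne0$. Hence $\partial_a^\delta\FC_\Delta=\partial_a^0\LC(u_b-\delta u_a)\simeq\partial_a^0\LC(u_b-\delta u_{a+1})$, and (i) applies. For $j=b$ use \eqref{T1} with $i=b-1$ in the same way.
\end{proof}

\section{Overlapping segments}

In this section $\Lambda=R$, $\varrho$ is an unramified character, $e\ge3$, and $d=e+h$ with $1\le h<e$. In $[1,d]$ the letters $1,\dots,h$ are double and the letters $h+1,\dots,e$ are simple. The integer $r$ plays no role in \S\S\ref{s-one} and \ref{s-ind}.

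\subsection{Characters of $D^\times$}

Let $\GC$ be the extension by zero of the character of $D^\times$ whose parameter over $E$ is given by $[1,d]$.

\begin{prop}\label{ident2}
If $h<d/r$, then $\GC$ is a shift of a simple twist of $\FC_{[1,d]}$.
\end{prop}

\begin{proof}
The vector $\beta=\theta-u_d$ is supported on the $\lceil kd/r\rceil$ with $0<k<r$. These lie in $[h+1,e]$, so $T_\beta$ is a simple twist. Let $\one$ be the rank one local system on $\Bun_d$, pulled back by the determinant, with stalk $\Speh_{[1,d]}$ at the trivial bundle. Let $\one_k$ be its part in degree $k$, and $\one_k^u$ the restriction of that to the closed unstable locus. With $\FC=\FC_{[1,d]}$ we have triangles
\[
\FC\to\one_1\to\one_1^u,\qquad\GC\to\one_r\to\one_r^u .
\]
By the projective bundle formula, $T_j\one$ is a shift of $\one$ for each simple $j$. So a shift $T$ of $T_\beta$ satisfies $T\one_r=\one_1$.

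We claim that $T\one_r^u$ and $T^{-1}\one_1^u$ vanish on the semistable locus. Hecke correspondences are quasi-compact, so it suffices to treat the restriction of $\one$ to one unstable stratum, extended by zero. Let the first Harder--Narasimhan step have rank $a$ and degree $\delta$. That restriction is $X_1*X_2$, where $X_1\boxtimes X_2$ is, up to shift, the restriction to a stratum of a character of $M^{\mathrm{ab}}(K)$. This character does not depend on the degrees \cite{HI}. In degree $0$ it is the Jacquet module of $\Speh_{[1,d]}$, so $X_1$ has content $\gamma=[d-a+1,d]$. The functors $T^{\mp1}$ change $\delta$ by $\pm\beta(\gamma)=\pm(\lceil ra/d\rceil-1)$. They therefore exchange the conditions $\delta>a/d$ and $\delta>ra/d$, and Lemma~\ref{supp}(i) proves the claim.

It follows that $R\!\Hom(X,X')=0$ for $X\in\{\FC,T\GC\}$ and $X'\in\{\one_1^u,T\one_r^u\}$. So there are unique maps over $\one_1$ between any two of $\FC$ and $T\GC$, whence $T\GC\simeq\FC$.
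\end{proof}

\begin{defi}
An object $X$ whose letters are simple or double is \emph{free} if $\Gamma T_\beta X$ is torsion free for every $\beta$.
\end{defi}

Freeness is preserved by simple twists, and by $\partial_j^0$ for simple $j$.

\begin{lemm}\label{cut}
Let $[a,b]$ be overlapping with $\FC_{[a,b]}$ free, and let $i,i+1$ be simple. Then $\FC_{[i+2,b]}*\FC_{[a,i]}$ and $\FC_{[a,i-1]}*\FC_{[i+1,b]}$ are free. Over $E$, a simple twist of one of them is killed by $\Gamma$ unless both factors have degree $0$.
\end{lemm}

\begin{proof}
By Lemma~\ref{ends}, $\partial_i^0$ and $\partial^0_{i+1}$ kill $\FC_{[a,b]}$. Apply $\partial_{i+1}^0$ to \eqref{T1} with $\lambda=u_b$, and $\partial_i^0$ to \eqref{T2} with $\lambda^+=u_b$. By \eqref{mackey2}, each of our two objects is a shifted simple twist of $\partial_j^0\LC(\mu)$, where $j\in\{i,i+1\}$ and $\mu_j=1$. So it is free. Over $E$, a twist of $\partial_j^0\LC(\mu)$ with nonzero stalk has $x_{j-1}\ge1$ and $x_j\le0$, by Theorem~\ref{banal}. As $x_{j-1}=x_j+1$, we get $x_j=0$. This is the degree of the factor attached to $[j+1,b]$.
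\end{proof}

\subsection{One double letter}\label{s-one}

\begin{prop}\label{h1}
$\FC_{[1,e+1]}$ is free.
\end{prop}

\begin{proof}
We must treat $Y(\lambda)=\Gamma T_{\wedge^kV_1}\LC(\lambda)$, where $k\in\{0,1,2\}$ and $|\lambda|=k$. The vector $\lambda$ is determined by $x_2,\dots,x_{e-1}$, and Proposition~\ref{tri} applies for $2\le i\le e-1$. Let $\Psi$ be the Whittaker functor, defined after adjoining the $p$-power roots of unity. By Lemma~\ref{A2} it suffices to show that $\Psi Y$ and all $\Phi_wY$ are torsion free.

\emph{The cases $k=0,2$.} Put $\mu=\lambda$ if $k=0$, and $\mu=\lambda-u_1-u_{e+1}$ if $k=2$. The operator $T_{\wedge^kV_1}$ turns the middle terms of the two triangles into products of $\LC_A(\mu)$ and $\LC_B(\mu)$. The proof of Theorem~\ref{banal}, applied for one value of $i$, shows that $\Phi_wY$ is zero or a shift of $\Phi_w$ of an induced lattice.

For $x_i(\mu)=0$ the two induced lattices are not generic, because $x_e(\mu)=1$ if $k=0$ and $x_1(\mu)=1$ if $k=2$. The triangles then give $\Psi Y(\lambda)\simeq\Psi Y(\lambda^+)\simeq\Psi Y(\lambda)[-2]$, so these bounded complexes vanish. For other values of $x_i$, the complex $Y$ is a shift of $Y(\lambda)$ or $Y(\lambda^+)$.

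\emph{The case $k=1$.} Over $E$ we have $Y(\lambda)=\Gamma\LC(\lambda-u_1)\oplus\Gamma\LC(\lambda-u_{e+1})$. The $i$-th coordinates of these summands are $x_i$ and $x_i-1$. The middle terms are now extensions of two products, in which the $A$-factor has degree $x_i$ or $x_i-1$. As before, $Y$ is independent of $x_i$ up to shift in each of the ranges $x_i\ge2$ and $x_i\le0$. For $\lambda=u_{e+1}$, where all $x_i=1$, it is torsion free by Theorem~\ref{LT}. Starting there, we first change some $x_i$ from $1$ to $2$, and then others from $1$ to $0$.

If $x_i(\lambda)=1$, then \eqref{T1} gives a triangle
\[
Y(\lambda^+)[1]\to M\to Y(\lambda),\qquad M=\Gamma\LC_A(\lambda-u_{e+1})\times\Gamma\LC_B(\lambda),
\]
and $M$ is torsion free. If $i$ precedes $i+1$ in $w$, then $\Phi_wY(\lambda^+)=0$ by Lemma~\ref{inf}. Otherwise $\Phi_wM\to\Phi_wY(\lambda)$ vanishes over $E$, since it lands in the second summand, which $\Phi_w$ kills. So $\Phi_wY(\lambda^+)$ is torsion free if $\Phi_wY(\lambda)$ is.

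If $x_i(\lambda)=0$, then \eqref{T2} gives $Y(\lambda)\to M'\to Y(\lambda^+)[1]$ with $M'=\Gamma\LC_B(\lambda-u_1)\times\Gamma\LC_A(\lambda)$. The same argument applies, with the two orders and the two summands exchanged. Hence all $\Phi_wY(\lambda)$ are torsion free.

The lattice $M'$ is never generic, and $M$ is generic only at the first step, where $\lambda=u_{e+1}$. So only this step remains to be checked for $\Psi$. There $M=\St_A\times\St_B$ sits in degree $0$, and the only possible torsion in $Y(\lambda^+)$ is the cokernel $C$ of $M\to H^0Y(\lambda)$. By Theorem~\ref{banal} $C$ is torsion, so all $\Phi_wC$ vanish by what precedes. Up to a character, $H^0Y(\lambda)$ is the middle compactly supported cohomology of Drinfeld's symmetric space. By \cite{SS} and duality, see also \cite{D1}, this is the Steinberg quotient of the locally constant $R$-valued functions on the flag variety. By second adjointness \cite[II.3.8]{Vi}, every irreducible quotient of it has a nonzero minimal Jacquet module. So $C=0$.
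\end{proof}

\subsection{Induction on the overlap}\label{s-ind}

\begin{theo}\label{free}
If $e-h\ge2$, then $\FC_{[1,e+h]}$ is free.
\end{theo}

\begin{proof}
By Proposition~\ref{h1} and induction, we may assume that $h\ge2$ and that $\FC_{[2,d]}$ and $\FC_{[1,d-1]}$ are free. Let $Y=\Gamma T_\beta\FC_{[1,d]}$.

\emph{Step 1.} Let $j$ be double. By Lemma~\ref{ends}(i), $\partial_j^0T_\beta\FC_{[1,d]}$ is zero or a shift of $T_\beta\FC_{[2,d]}$ or of $T_\beta\FC_{[1,d-1]}$. So $\partial_jY$ is torsion free. Thus $\partial_j$ kills the torsion of $H^*(Y)$ for every double letter $j$. By Lemma~\ref{A3} it remains to show that $\Phi_wY$ is torsion free for words of two kinds.

\emph{Step 2: $w=(i+1,\dots,e,1,\dots,h)w'$ with $h<i<e$.} Apply $\Phi_w\Gamma T_\beta$ to \eqref{T1}. The second arrow vanishes over $E$. Indeed, on a summand with $x_i\ge1$ its source is zero, and on a summand with $x_i\le0$ its target is zero by Theorem~\ref{banal}. By Lemma~\ref{inf} and increasing induction on $x_i$, it suffices to show that
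\[
\Phi_w\Gamma T_{\beta'}(\FC_A*\FC_B),\qquad A=[i+1,d],\quad B=[1,i],
\]
is torsion free for every $\beta'$.

Remove the letters $i+1,\dots,e,1,\dots,h$ one after the other. The simple letters are taken from the first factor, by \eqref{mackey2}. For a double letter $j$ only $\partial_j^0$ and $\partial_j^1$ occur, so Lemma~\ref{mackey} applies. By Lemma~\ref{ends}(i), these kill $\FC_B$ except for $\partial_1^0$. We obtain a filtration, split over $E$, with pieces of two sorts.

In a piece of the first sort all these letters are taken from $\FC_A$. It is a tensor product of two complexes of the form $\Phi\Gamma\LC_A(\mu)$ and $\Phi\Gamma\LC_B(\mu)$, so it is torsion free by Theorem~\ref{banal}.

In the remaining piece, present if $\beta'_1\le1$, the letter $1$ is taken from $\FC_B$. It is a shift of $\Phi_{w''}\Gamma T_{\beta'}(\FC_A*\FC_{[2,i]})$, where $w''$ is $w$ with its first $1$ deleted. The word $w''$ begins with $i+1$, and the letter $i+2$ is simple in $[2,d]$. By \eqref{mackey2} and Lemma~\ref{ends}, $\partial_{i+1}^\delta(\FC_A*\FC_{[2,i]})$ is zero or a shifted simple twist of $\FC_{[i+2,d]}*\FC_{[2,i]}$. This is free by Lemma~\ref{cut} for $[2,d]$.

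\emph{Step 3: $w=(h+1,h,\dots,1)w'$.} Use \eqref{T2} with $i=h+1$. After $\Phi_w\Gamma T_\beta$ the second arrow again vanishes over $E$: its source is zero on summands with $x_i\le-1$, and its target on the others. Decreasing induction on $x_i$ reduces us to $\Phi_w\Gamma T_{\beta'}(\FC_{[1,h+1]}*\FC_{[h+2,d]})$. Among the letters $h+1,h,\dots,1$, only $h$ can be taken from the second factor. The pieces in which it is not are torsion free by Theorem~\ref{banal}. The remaining piece comes, as in Step 2, from a simple twist of $\FC_{[1,h]}*\FC_{[h+2,d-1]}$. This is free by Lemma~\ref{cut} for $[1,d-1]$.
\end{proof}

\subsection{One simple letter}

\begin{theo}\label{char}
If $h<d/r$, then $\Gamma T_{\wedge^rV}\GC$ is torsion free.
\end{theo}

\begin{proof}
We must treat $Y=\Gamma T_\beta\GC$ with all $\beta_j\ge0$. If $e-h\ge2$, apply Proposition~\ref{ident2} and Theorem~\ref{free}. Otherwise $e=h+1$ and $d=2h+1$, so $r=2$ and $h\ge2$. Step 1 above still applies. By Lemma~\ref{A2} it remains to treat $\partial_eY$. Since $\partial^\delta\GC=0$ for $\delta>0$, it suffices to show that $\partial_e^0\GC$ is free.

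The quotient of $\OC(2/d)$ by a subbundle $\OC$ has all slopes $>2/d$, so it is $\OC(1/h)^2$. An extension of $\OC(1/h)^2$ by $\OC$ is unstable exactly when it splits over a subbundle $\OC(1/h)$. Put $D'=\End\OC(1/h)$ and $\mathcal B=\Ext^1(\OC(1/h),\OC)$. The stable extensions form the complement in $\mathcal B^2$ of a family of copies of $\mathcal B$, indexed by $\mathbb P^1(D')$ and meeting only at $0$. In its compactly supported cohomology, $K^\times$ acts on the contributions of $\mathcal B^2$, of these copies, and of the origin by $\chi^2$, $\chi$ and $1$, where $\chi=\nu^{\pm h}$. All three contributions are nonzero over $E$, so their letters are $1,h+1,2h+1$ in one order or the other. These are distinct modulo $e$. Hence $\partial_e^0\GC$ is the middle contribution, which is parabolically induced from a character. Up to shift,
\[
\partial_e^0\GC=\FC_A*\FC_B,\qquad\{A,B\}=\{[1,h],[e+1,d]\}.
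\]

The letter $e$ is now absent, so torsion is detected by the functors $\partial_j$. By Lemmas~\ref{mackey} and~\ref{ends}, it suffices to show that $X=\FC_{A'}*\FC_{B'}$ is free when $(A',B')$ is obtained by deleting one end of $A$ or of $B$. By Lemma~\ref{cut} for $[2,d]$ and $[1,d-1]$, the two objects
\[
\FC_{[2,h]}*\FC_{[e+1,d]},\qquad\FC_{[e+1,d-1]}*\FC_{[1,h]}
\]
are free. We claim that $X$ has the same reduction to $\F$ as one of them, say $X_0$. This is clear if the shorter segment comes first, so it is enough to see that the two factors commute over $\F$. Twisting by $\wedge^2V_h$ or by $\wedge^2V_1$ turns $X$ into a shift of $\ez{\St_{A'}\times\St_{B'}}$ or of $\ez{\Speh_{A'}\times\Speh_{B'}}$. The segments are unlinked modulo $e$, so these products have irreducible reduction \cite{MS}, independent of the order.

The complexes $\Gamma T_\beta X$ and $\Gamma T_\beta X_0$ are admissible \cite{HHS}. Take invariants under a principal congruence subgroup, and compare the total dimensions of cohomology. Over $\F$ they agree. Over $E$, the summands in which both factors have degree $0$ contribute equally, and by Lemma~\ref{cut} nothing else contributes for $X_0$. Since $X_0$ is free, the dimension for $X$ over $\F$ is at most that over $E$. So $X$ is free.
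\end{proof}

\section{Torsion}

\subsection{The cases $e<d-d/r$ and $e=d$}

Put $m=\lceil d-d/r\rceil$. For a subset $S\subset[1,d]$ with $r$ elements, define $x_i(S)$ as in Corollary~\ref{rat} with $t=d$. With $S_0=[1,r]$, put
\[
v(S)=N-\sum_if(x_i(S)),\qquad\ell(S)=\sum_{j\in S}j-\sum_{j\in S_0}j,\qquad J(S)=\{i:x_i(S)\le0\}.
\]
We have $v(S_0)=0$ and $x_i(S_0)\ge1$, with equality exactly when $i=1$ or $i\ge m$.

\begin{lemm}\label{comb}
\emph{(i)} $v(S)\ge\ell(S)$, and $v(S)=2\ell(S)$ if $J(S)=\emptyset$. If $0<v(S)\le2$, then $J(S)=\emptyset$.

\emph{(ii)} Let $2\le e<m$. Suppose that $S\ne S_0$ is congruent to $S_0$ as a multiset modulo $e$, and that $v(S)\le2e-2$. Then $d<2e$ and $\emptyset\neq J(S)\subset[m,d-1]$.
\end{lemm}

\begin{proof}
(i) View $S$ as a Young diagram with $\ell(S)$ boxes in the $r\times(d-r)$ rectangle. Adding the box $(a,b)$ lowers $x_i$, for $i=r-a+b$, from $y+1$ to $y=r-a-\lfloor ri/d\rfloor$. So $v(S)$ is the sum over the diagram of the weights $f(y+1)-f(y)\in\{0,1,2\}$. The weight is nonincreasing in $a$ and in $b$. Its mean over the rectangle is $1$, since $v=N$ for the full rectangle. The indicator function of the diagram is also nonincreasing in both variables. Chebyshev's sum inequality, applied in each variable, gives $v\ge\ell$.

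If $J(S)=\emptyset$, all weights in the diagram are $2$. The first box has weight $2$, as $1<r<m$, and a second box has weight at least $1$. This gives the last assertion.

(ii) Here $e$ divides $\ell(S)$, so $\ell(S)=e$ by (i). Thus $S$ is obtained from $S_0$ by replacing some $a\le r$ by $a+e$. Then $J(S)$ is the set of $i\in[a,a+e-1]$ with $x_i(S_0)=1$, and $v(S)=2e-|J(S)|$. So $|J(S)|\ge2$. As $e<m$, this excludes $a=1$. Therefore $J(S)\subset[m,d-1]$ and $a+e-1\ge m+1$, whence
\[
e\ge m+2-r>\frac d2+\frac{(r-2)(d-2r)}{2r}\ge\frac d2.\qedhere
\]
\end{proof}

\begin{prop}\label{N1}
If $e<d-d/r$ or $e=d$, then $\UC_{r,d}$ has torsion.
\end{prop}

\begin{proof}
Suppose not. Let $P$ be the projective cover over $R$ of the trivial representation of the finite group $D^\times/\varpi^\Z(1+\mathfrak p_D)$. Then $\ez P$ has content $[1,d]$ for a suitable unramified character $\varrho$. Let $\beta_j$ be the number of elements of $S_0$ congruent to $j$ modulo $e$. By Lemma~\ref{crit}, $Y=\Gamma T_\beta\ez P$ is torsion free. Put $e'=\max(e,2)$. Let $H=GL_d(\OC_K)$ if $e\ge2$, and $H=SL_d(\OC_K)$ if $e=1$.

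The group $\OC_D^\times$ acts on $P$ through an $l$-group, so Corollary~\ref{rat} describes $Y\otimes E$ with $s=0$. A constituent of $P\otimes E$ restricts to a Frobenius orbit of characters of $\F_{q^d}^\times$ of $l$-power order, and its invariant $g$ is the length of this orbit.
\begin{itemize}
\item If $g=1$, it is a character congruent to $1$, unramified if $e\ge2$. It contributes one term in degree $N-v(S)$ for each $S\equiv S_0\pmod e$.
\item If $g>1$, then $e\mid g$, so $g\ge e'$. With $t=d/g$, it contributes only in degrees at most $\sum_{i<t}\bigl(2r-2\lfloor ri/t\rfloor-1\bigr)=r(t-1)<N$.
\end{itemize}
So the top cohomology $L=H^N(Y)$ is a nonzero lattice with trivial action of $H$.

The class $c_{e'}$ acts by zero on $\ez P$, since $\Ext^k_{D^\times}(P,P)=0$ for $k\ge2$. By \S\ref{s-chern} it acts by zero on $Y$, while it is nonzero in $\Ext_H^{2e'}(L,L)$. By Lemma~\ref{gap},
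\begin{equation}\label{ext}
\Ext_H^{2e'-1-v}(H^{N-v}(Y),L)\ne0\quad\text{for some }1\le v<2e'.
\end{equation}
These groups can be computed on the finite group $H/(H\cap U)$, after taking invariants under $H\cap U$.

\emph{Let $e=d$.} Then $S_0$ is the only $S$, and $g>1$ means $t=1$. The only other cohomology group is $Q=H^0(Y)$, which is cuspidal. The Solomon--Tits complex of $GL_d(\F_q)$ is an exact sequence $0\to R\to C^0\to\dots\to C^{d-2}\to\St\to0$, in which the $C^i$ are sums of modules induced from proper parabolic subgroups. So $\Ext_H^k(Q,L)=0$ for $k\le d-2$. But $N\ge2(d-2)$ gives $2d-1-N\le3\le d-2$. This contradicts \eqref{ext}.

\emph{Let $e<d-d/r$.} The constituents with $g>1$ play no role in \eqref{ext}. Indeed $r$ and $d-r-t+1$ are both at least $2$, so
\[
N-r(t-1)=r(d-r-t+1)\ge2(d-t-1)\ge2e'.
\]
For the last inequality, $d-t-1\ge g$ if $t\ge2$, since $d\ge5$; and if $t=1$ then $e'\le d/2$, since $e\mid d$.

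For $v=2e'-1$, Lemma~\ref{comb}(i) gives $J(S)\ne\emptyset$. Such terms have no $H$-coinvariants over $E$, so the $\Hom$ group in \eqref{ext} is zero. Hence $v\le2e'-2$.

If $e=1$, Lemma~\ref{comb}(i) shows that $v=2$ and that $H$ acts trivially on $H^{N-2}(Y)$. As $H^1(H,R)=0$, this is a contradiction.

If $e\ge2$, Lemma~\ref{comb}(ii) applies. Each term in degree $N-v$ is then a constituent, other than the character, of a representation induced from an unramified character of a Levi subgroup with a block of size $\ge m$. Its $U$-invariants consist of unipotent representations with partitions $\mu\ne(d)$ such that $\mu_1\ge m>e$. By Lemma~\ref{A4} these lie outside the principal block. This again contradicts \eqref{ext}.
\end{proof}

\subsection{The case $\gcd(e,d)>1$}\label{s-gcd}

\begin{prop}\label{N3}
If $d-d/r<e<d$ and $g=\gcd(e,d)>1$, then $\UC_{r,d}$ has torsion.
\end{prop}

\begin{proof}
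Suppose not. Let $\varrho$ be an integral supercuspidal representation of $GL_g(K)$ of depth zero. Since $e\nmid d$, its reduction is supercuspidal, of period $\epsilon=e/g\ge2$. Put $t=d/g$, $h=t-\epsilon$ and $m=\lceil t-t/r\rceil$. Then $1\le h<t/r$. So the letters $\lceil kt/r\rceil$ with $0<k<r$ are distinct and simple in $[1,t]$; the last one is $m$. Let $\rho$ be a lattice in the transfer of $\St_{[1,t]}$ to $D^\times$. It is projective over $\OC_D^\times$. As $g\ge2$,
\[
W=V_1^{\otimes2}\otimes\bigotimes_{k=1}^{r-2}V_{\lceil kt/r\rceil}
\]
is a summand of $\wedge^rV$. Put $X=\partial_1^0\partial_2^0\cdots\partial_h^0\,T_W\ez\rho$. This is an object on $\Bun_e$ in which every letter is simple, and $\Gamma X$ is torsion free by Lemma~\ref{crit}.

\emph{A gap in $\Gamma X$.} Over $E$ the bundle $V_1$ splits according to the letters $1$ and $\epsilon+1$. In Corollary~\ref{rat}, choosing the letter $1$ twice gives $x_i=2$ for $i<m$ and $x_i=1$ for $i\ge m$. Each replacement of $1$ by $\epsilon+1$ lowers $x_1,\dots,x_\epsilon$ by one.

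With no replacement we get $\Speh_{[1,t]}$, in some degree $n$. It contributes copies of $\Speh_{[1,\epsilon]}$ to $\Gamma X$. With one replacement, $x_1=\dots=x_h=1$ and $x_\epsilon=0$. In every word, $1$ is then preceded by $h+1$, and $\epsilon+1$ by $\epsilon$. So no word begins with $(h,\dots,1)$ modulo $\epsilon$, and nothing is contributed. With two replacements the degree drops by
\[
3(m-1)+(\epsilon-m+1)=\epsilon+2m-2\ge2\epsilon,
\]
because $2m\ge t+1\ge\epsilon+2$. Hence the top cohomology $L=H^n(\Gamma X)$ is a nonzero lattice in a multiple of $\Speh_{[1,\epsilon]}$, and $H^{n-v}(\Gamma X)=0$ for $0<v<2\epsilon$.

\emph{The Lefschetz operator.} On the Hecke stack of $V$, the cokernel of the modification is a line bundle. Its first Chern class gives a Weil-equivariant transformation $\eta:T_V\to T_V[2](1)$. The $g$-th power of a Frobenius element acts on the $\tau_j$ by scalars which are distinct modulo $l$ for distinct letters. Let $T^{(j)}\simeq T_{V_j}^{\oplus g}$ be the corresponding generalized eigenspaces in $T_V$. Then $\eta$ maps each of them to the next one in a cyclic order, and $\eta^\epsilon$ restricts to a transformation $\zeta:T^{(m)}\to T^{(m)}[2\epsilon]$.

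We have $\zeta=0$ on $\ez\rho$, because $T_m$ is an equivalence and $\Ext^{2\epsilon}_{D^\times}(\rho,\rho)=0$. The transformation $\zeta$ commutes with $T_W$, as one sees by placing the legs of $T_W$ at another point of the curve. It also commutes with $\partial_j^0$ for $j\ne m$. Indeed $\partial_j^0T^{(m)}$ comes entirely from the stratum in Proposition~\ref{filt} on which the quotient bundle is modified, and there $\eta$ is the class attached to the quotient. So $\zeta=0$ on $X$.

Let $X'$ be the direct image of $L$ from the trivial bundle, and consider the adjunction map $X\to X'[-n]$. By Lemma~\ref{gap}, $\Hom(X',X'[2\epsilon])\to\Hom(X,X'[2\epsilon-n])$ is injective. Since $T^{(m)}$ is a sum of copies of an equivalence, $\zeta=0$ on $X'$. Hence $\eta^{2\epsilon}=0$ on $T_VX'$.

In rank $e$, the pullback of the top Chern class $c_e(\EC_x)$ to the Hecke stack is a multiple of $\eta$. So $T_m(c_e^{2\epsilon})=0$ on $T_mX'$, and $c_e$ acts nilpotently on $L$. Let $\sigma\in GL_e(\OC_K)$ have order $l$. By \S\ref{s-chern}, $c_e$ is invertible in the Tate cohomology of $\langle\sigma\rangle$. So $L^U$ is projective over $R[\sigma]$, and its character vanishes at $\sigma$. This forces $l$ to divide $\dim\Speh_{[1,\epsilon]}^U$, contrary to Lemma~\ref{A4}.
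\end{proof}

\subsection{Proof of the main theorem}

Recall that $2\le r<d/2$, so that $d-d/r$ is not an integer and is at least $d/2$.

Suppose that $e>d$, or that $d-d/r<e<d$ and $\gcd(e,d)=1$. Then $l\nmid q^d-1$, and we apply Lemma~\ref{crit}. Let $\rho$ be the transfer of $\St_{[1,t]}$, with $d=gt$. If $e>d$, the segment is banal. If $e<d$ and $g\ge2$, then $e$ is prime to $g$ and $t\le d/2<e$, so the segment is again banal. In these cases Corollary~\ref{rat} applies. If $e<d$ and $g=1$, then $\rho$ is a character. Twisting by a character of the determinant, we may assume it unramified, and Theorem~\ref{char} applies. So $\UC_{r,d}$ is torsion free.

In all other cases $e<d-d/r$, or $e=d$, or $d-d/r<e<d$ with $\gcd(e,d)>1$. There is then torsion by Propositions~\ref{N1} and~\ref{N3}. This proves Theorem~\ref{main}.\qed

\appendix
\section{Background on representations}

We use the following results of \cite{Vi,MS}. A cuspidal $\overline\F_l$-representation which is not supercuspidal is invariant under $\nu$, and its supercuspidal support contains every twist $\bar\varrho_j$ of some $\bar\varrho$ equally often. A product $\pi\times\pi'$ of two cuspidal representations is irreducible unless $\pi'\simeq\pi\nu^{\pm1}$.

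\subsection{Words}\label{a-words}

A \emph{word} $w=(w_1,\dots,w_t)$ is an ordering of a content. For a representation $\pi$ of that content, $\Phi_w\pi$ is the summand of the Jacquet module for $GL_g^t$ on which the $k$-th factor has content $w_k$. We call $w$ a word of $\pi$ if $\Phi_w\pi\ne0$. The functors $\Phi_w$ are exact, and the words of $\pi\times\pi'$ are the shuffles of those of $\pi$ and $\pi'$.

By \cite[\S2]{Ze}, the constituents of $\varrho_a\times\dots\times\varrho_b$ over $E$ are representations $\pi_I$ indexed by the subsets $I\subset[a,b-1]$. The words of $\pi_I$ are those in which $i+1$ precedes $i$ exactly for $i\in I$, each with multiplicity one. We have $\St_{[a,b]}=\pi_\emptyset$ and $\Speh_{[a,b]}=\pi_{[a,b-1]}$.

\begin{lemm}\label{A1}
Let $\Delta$ be banal over $R$. Then $\bar\varrho$ is supercuspidal and $\epsilon>t$. Every nonzero representation of content $\Delta$ has a word, and each $\pi_I$ has irreducible reduction.
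\end{lemm}

\begin{proof}
If $\bar\varrho\nu^i\simeq\bar\varrho$, central characters give $q^{gi}\equiv1$. This proves the first assertion. Some letter is therefore missing from $\Delta$, so only the $\bar\varrho_j$ occur in cuspidal supports, which proves the second. For $i,j\in\Delta$ with $|i-j|>1$, the product $\bar\varrho_i\times\bar\varrho_j$ is irreducible. So the set of words of an irreducible representation is stable under exchanging two such letters in adjacent positions. These exchanges act transitively on the words of $\pi_I$.
\end{proof}

\begin{lemm}\label{A2}
Let $[1,d]$ be overlapping, with $d=e+h$. If $j$ is simple, $\pi_{[j,d-1]}$ has irreducible reduction. If an irreducible $\overline\F_l$-representation $\pi$ of this content has no word, then $\partial_j\pi\ne0$ for some double letter $j$, and $\pi$ is generic if $h=1$.
\end{lemm}

\begin{proof}
The $U$-invariants of $\pi_{[j,d-1]}$ form the unipotent representation of the hook $(d-j+1,1^{j-1})$. None of its hook lengths is divisible by $e$, so it has defect zero and irreducible reduction. Every constituent of the reduction of $\pi_{[j,d-1]}$ has depth zero, hence nonzero $U$-invariants. This proves the first assertion.

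If $\pi$ has no word, its cuspidal support consists of a cuspidal representation $\pi_0$ of $GL_e(K)$ and of $\bar\varrho_1,\dots,\bar\varrho_h$. Each $\bar\varrho_j\times\pi_0$ is irreducible and generic. So $\pi$ embeds in a product in which $\pi_0$ comes last, and the second assertion follows.
\end{proof}

\subsection{The Serre relations}

The link between exponents and affine Lie algebras used here is due to Ariki \cite{Ar}.

\begin{lemm}\label{A3}
Let $h\ge1$ and $e-h\ge2$. Let $\pi$ be an irreducible $\overline\F_l$-representation of content $[1,e+h]$ with $\partial_j\pi=0$ for $1\le j\le h$. Then $\pi$ has a word beginning with $(h+1,h,\dots,1)$, or with $(i+1,\dots,e,1,\dots,h)$ for some $h<i<e$.
\end{lemm}

\begin{proof}
Let $\mathsf U$ be the $\Q$-algebra with generators $f_j$, $j\in\Z/e$, and the Serre relations of type $A_{e-1}^{(1)}$. The rule $f_{w_d}\cdots f_{w_1}\mapsto\dim\Phi_w\pi$ defines a linear form on $\mathsf U$. Indeed, by \cite{MS} the class of $\pi$ is a combination of products of characters. For a character the rule is a matrix coefficient of the representation with basis $(v_i)_{i\in\Z}$ in which $f_jv_i$ is $v_{i-1}$ if $i\equiv j$ and $0$ otherwise. Shuffles correspond to tensor products.

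This form is nonzero by Lemma~\ref{A2}, and it factors through $\mathsf M=\mathsf U/\sum_{j=1}^h\mathsf Uf_j$. For $j\le h$, left multiplication by $f_j$ on $\mathsf M$ is induced by the derivation $\ad f_j$. These derivations kill $f_i$ for $h+1<i<e$. The letters $e,1,\dots,h$ span a diagram of finite type $A$. So the only nonzero iterated images of $f_e$ are the $\ad f_j\cdots\ad f_1(f_e)$ with $j\le h$. Likewise those of $f_{h+1}$ are the $\ad f_j\cdots\ad f_h(f_{h+1})$. Put
\[
y_e=\ad f_h\cdots\ad f_1(f_e),\qquad y_{h+1}=\ad f_1\cdots\ad f_h(f_{h+1}),\qquad y_i=f_i\quad(h+1<i<e).
\]
Each double letter occurs twice. So the weight space of $\mathsf M$ for our content is spanned by the products of $y_{h+1},\dots,y_e$ in all orders, and the form is nonzero on one of these. Since the $\ad f_j$ kill all the $y_i$, such a product is the class of a word. This word is obtained from an ordering of the simple letters by inserting $1,\dots,h$ after $e$ and $h,\dots,1$ after $h+1$.

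For $|i-i'|>1$ the elements $y_i$ and $y_{i'}$ commute, because the sum of their weights is not a root. So only the relative order of consecutive simple letters matters. If $i+1$ precedes $i$ for some $i$, take the largest such $i$ and move $i+1,\dots,e$ to the front. Otherwise the ordering begins with $h+1$.
\end{proof}

\subsection{Finite general linear groups}

\begin{lemm}\label{A4}
\emph{(i)} Let $2\le e\le d<2e$. A unipotent representation of $GL_d(\F_q)$ in the principal $l$-block, with partition $\mu\ne(d)$, has $\mu_1<e$.

\emph{(ii)} If $\varrho$ has depth zero and $g\epsilon=e$, then $\dim\Speh_{[1,\epsilon]}^U$ is prime to $l$.
\end{lemm}

\begin{proof}
(i) By \cite{FoS}, $\mu$ is obtained from $(d-e)$ by adding a rim hook of length $e$. If the hook avoids the first row, then $\mu_1=d-e<e$. Otherwise, as $\mu\ne(d)$, it has $d-e+1$ boxes in the second row, and $\mu_1\le e-1$.

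(ii) These invariants form the semisimple character of $GL_e(\F_q)$ attached to an element with centralizer $GL_\epsilon(\F_{q^g})$. Its degree is $\prod_{i=1}^e(q^i-1)\big/\prod_{i=1}^\epsilon(q^{gi}-1)$. In each product the only factor divisible by $l$ is $q^e-1$.
\end{proof}

\end{document}
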